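\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rH}{\mathrm{H}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}

\title{On $2$-nilpotent obstructions to the Hasse principle\\ over $p$-adic function fields}
\author{Claude}
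\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be the function field of a $p$-adic curve. We construct a homogeneous space of $\SL_n$ over $K$, with finite $2$-nilpotent stabilizer, which has no rational point but has a point over the completion at every discrete valuation. These local points are all rationally equivalent to one global zero-cycle of degree $1$. No reciprocity law in unramified cohomology can explain such a failure, so the analogue over $K$ of Colliot-Th\'el\`ene's conjecture on rationally connected varieties is false. For $K=\Q_p(t)$ we give a similar counterexample to weak approximation.
\end{abstract}

\section{Introduction}

A reciprocity law is a linear condition. Zero-cycles satisfy it as well as rational points, and an obstruction built from it cannot distinguish a point from a rationally equivalent zero-cycle. Over a number field, Colliot-Th\'el\`ene has conjectured that nothing is lost for rationally connected varieties: the Brauer--Manin obstruction should account for every failure of the Hasse principle and of weak approximation \cite{CT03}. The function field of a $p$-adic curve has reciprocity laws of its own, which are known to be sufficient for tori and for homogeneous spaces of $\SL_n$ with commutative stabilizers. We show that they are no longer sufficient when the stabilizer is finite and $2$-nilpotent.

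To be precise, let $C$ be a smooth, projective, geometrically integral curve over a finite extension $k$ of $\Q_p$, and let $K=k(C)$. Each closed point $v$ of $C$ gives a completion $K_v$ and an isomorphism $\inv_v:\rH^3(K_v,\Q/\Z(2))\to\Q/\Z$, and the invariants of a class defined over $K$ add up to $0$. Let $X$ be a smooth, geometrically integral $K$-variety. A family $(x_v)$ of local points which is a limit of rational points must then satisfy
\begin{equation}\label{eq:rec}
\sum_v\inv_v\xi(x_v)=0\qquad\text{for all }\xi\in\rH^3_{\nr}(K(X)/K,\Q/\Z(2)).
\end{equation}
This is the \emph{reciprocity obstruction}. It is the only obstruction to the Hasse principle for torsors under tori, by Harari--Szamuely \cite{HS} and Tian \cite{Tian22}. It is the only obstruction to weak approximation for tori, by Harari--Scheiderer--Szamuely \cite{HSS}, and for quasi-split reductive groups, by Tian \cite{Tian21}. Linh \cite{Linh} proved both statements for homogeneous spaces of $\SL_n$ whose stabilizer is an extension of a group of multiplicative type by a unipotent group. This includes finite abelian stabilizers.

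These results raise the problem of finding the analogue over $K$ of Colliot-Th\'el\`ene's conjecture; see \cite{Tian26}. A basic test case, which to our knowledge was open, is that of finite nilpotent stabilizers. Over number fields, Harpaz and Wittenberg \cite{HW} proved the conjecture for all finite supersolvable stabilizers.

There is more than one candidate for the analogue. The field $K$ has discrete valuations which do not come from closed points of $C$, and one can require local points at these as well. Colliot-Th\'el\`ene, Parimala and Suresh \cite{CTPS} found further reciprocity laws involving such valuations, and used them to explain failures of the Hasse principle. All of these obstructions come from a commutative diagram
\begin{equation}\label{eq:diagram}
\vcenter{\xymatrix{
X(K)\ar[r]\ar[d]&\CH_0(X^c)\ar[r]^-{\xi}\ar[d]&\rH^i(K,M)\ar[d]\\
\prod_vX(K_v)\ar[r]&\prod_v\CH_0(X^c_{K_v})\ar[r]^-{\xi}&\prod_v\rH^i(K_v,M)
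}}
\end{equation}
in which $X^c$ is a smooth projective compactification of $X$ and $\xi$ is an unramified class. A reciprocity law is a constraint on the image of the right vertical map. Hence none of these obstructions can exclude a family $(x_v)$ whose image in $\prod_v\CH_0(X^c_{K_v})$ comes from $\CH_0(X^c)$.

Section~\ref{sec:rec} attaches a homogeneous space $X$ to the problem of lifting a tuple of Kummer classes to a finite group $N$. When $N$ is $2$-nilpotent, this problem is governed by a boundary map $\delta$, which is a cup product. Section~\ref{sec:delta} evaluates $\delta$ along an interval of valuations, and finds that a rational point of $X$ produces a chain of commuting elements of $N$. Section~\ref{sec:hex} constructs a group $N$ in which the relevant elements fall into two families. No chain joins the two families over $K$, but over a quadratic extension they are joined, and this makes them indistinguishable in $\CH_0$.

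Section~\ref{sec:main} combines these calculations to prove the following.

\medskip
\noindent\textbf{Theorem~\ref{thm:HP}} (for $p$-adic $k$). \emph{There are a homogeneous space $X$ of $\SL_n$ over $K$, whose geometric stabilizer is a finite nilpotent group of class $2$, and a zero-cycle $z$ of degree $1$ on $X$, such that:
\begin{itemize}
\item $X^c(K)=\emptyset$;
\item for every discrete valuation $v$ of $K$, some point of $X(K_v)$ is rationally equivalent to $z$ on $X^c_{K_v}$.
\end{itemize}}

\noindent The variety $X^c$ is geometrically unirational, hence rationally connected. The analogue of Colliot-Th\'el\`ene's conjecture therefore fails over every $p$-adic function field, whichever of the above reciprocity laws are used to formulate it. The stabilizer is supersolvable, so the analogue of the theorem of Harpaz and Wittenberg fails too. Theorem~\ref{thm:WA} gives the corresponding counterexample to weak approximation over $k(t)$, at the two places $t=0$ and $t=\infty$. The proofs use valuations with value group of rational rank $2$, so they have no bearing on the conjecture over number fields.

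The closest earlier examples are the following. Florence \cite{Flo04} constructed homogeneous spaces with finite stabilizer which have a zero-cycle of degree $1$ and no rational point; there the point is already missing over a local field. Over function fields of curves over $\C((s))$, Izquierdo and Lucchini Arteche \cite{ILA} showed that the Brauer--Manin obstruction is insufficient for toric stabilizers. The method of following a discrete invariant along an interval is familiar over function fields of real curves \cite{CT96,Duc}, and commuting pairs in groups of class $2$ were used by Bogomolov \cite{Bog} to compute unramified Brauer groups.

\section{Reciprocity obstructions for homogeneous spaces with finite stabilizers}\label{sec:rec}

Until Section~\ref{sec:main}, $K$ is any field of characteristic $0$, with absolute Galois group $G_K$, and $\ell$ is an odd prime. In \ref{ssec:cycles} we record what diagram \eqref{eq:diagram} gives. In \ref{ssec:lifts} we define the homogeneous spaces to be studied and describe their points.

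\subsection{Zero-cycles and reciprocity laws}\label{ssec:cycles}

Let $X$ be a smooth, geometrically integral $K$-variety with smooth projective compactification $X^c$. Let $M$ be one of the Galois modules $\mu_m^{\otimes j}$ or $\Q/\Z(j)$. A class $\xi\in\rH^i_{\nr}(K(X)/K,M)$ can be evaluated at a point of $X^c$ over any field containing $K$. For each such field $L$, evaluation at closed points followed by corestriction defines a homomorphism
\[
\xi:\CH_0(X^c_L)\to\rH^i(L,M),
\]
and these homomorphisms are compatible with extension of $L$; see \cite{Rost,Mer}.

\begin{definition}
Let $\Omega$ be a set of discrete valuations of $K$. A family $(x_v)\in\prod_{v\in\Omega}X(K_v)$ is \emph{cohomologically global} if, for all $i$, $M$ and $\xi$ as above, the family $(\xi(x_v))_v$ is the image of an element of $\rH^i(K,M)$.
\end{definition}

\begin{lemma}\label{lem:global}
Suppose that there is a zero-cycle $z$ on $X^c$ such that $[x_v]=z$ in $\CH_0(X^c_{K_v})$ for all $v\in\Omega$. Then $(x_v)$ is cohomologically global.
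\end{lemma}

\begin{proof}
The class $\xi(z)\in\rH^i(K,M)$ restricts to $\xi(x_v)$ for every $v$.
\end{proof}

\begin{example}
Let $K$ be the function field of a $p$-adic curve, and let $\Omega$ consist of all its discrete valuations. A cohomologically global family satisfies \eqref{eq:rec}. It also satisfies the conditions of \cite{CTPS}, which say that the residues of the $\xi(x_v)$ along the prime divisors of a regular two-dimensional model form a cycle in the Bloch--Ogus complex. Indeed, the residues of a global class form a boundary in that complex.
\end{example}

\subsection{The variety of lifts of a Kummer torsor}\label{ssec:lifts}

Let $N$ be a finite \'etale $K$-group and let $\rho:N\to\mu_\ell^d$ be a surjective homomorphism with kernel $F$. Let $f=(f_1,\dots,f_d)\in(K^*)^d$, and let $T$ be the $\mu_\ell^d$-torsor
\[
y_1^\ell=f_1,\quad\dots,\quad y_d^\ell=f_d.
\]
A \emph{lift} of $T$ over a $K$-scheme $S$ is a right $N$-torsor $P\to S$ together with an $N$-equivariant $S$-morphism $P\to T_S$. Here $N$ acts on $T$ through $\rho$.

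Lifts are parametrized by a homogeneous space, in a way that is standard for embedding problems. Choose an embedding $N\subset\SL_n$ over $K$. Then $\mu_\ell^d=N/F$ acts on $\SL_n/F$ on the right. Define
\begin{equation}\label{eq:X}
X=\big((\SL_n/F)\times T\big)/\mu_\ell^d,
\end{equation}
where the action is diagonal. Thus $X(S)$ is the set of $\mu_\ell^d$-equivariant morphisms $T_S\to\SL_n/F$. The group $\SL_n$ acts on $X$ on the left, and over $\overline K$ we have $X\cong\SL_n/F$. A point $x\in X(S)$ determines the lift
\[
P_x=T_S\times_{\SL_n/F}\SL_n.
\]

\begin{lemma}\label{lem:points}
\begin{enumerate}
\item[(1)] Let $S$ be the spectrum of a field or a principal ideal domain containing $K$. Then $x\mapsto P_x$ induces a bijection from the $\SL_n(S)$-orbits in $X(S)$ to the isomorphism classes of lifts of $T$ over $S$.
\item[(2)] If $X^c(K)\neq\emptyset$, then $X(K)\neq\emptyset$.
\end{enumerate}
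\end{lemma}

\begin{proof}
(1) Let $P$ be a lift. The $N$-equivariant morphisms $P\to\SL_n$ are the sections of an $\SL_n$-torsor over $S$. Every such torsor is trivial, so these morphisms exist and form a single $\SL_n(S)$-orbit. Each of them induces a morphism $x:T_S=P/F\to\SL_n/F$ and an isomorphism $P\cong P_x$. Conversely, an isomorphism $P\cong P_x$ gives an equivariant morphism $P\to\SL_n$ inducing $x$.

(2) This is a special case of \cite{Flo06}. Since $X^c$ is smooth and has a $K$-point, its $K((u))$-points are Zariski dense. So $T$ has a lift over $K((u))$, and hence over the Puiseux field $\bigcup_mK((u^{1/m}))$. Base change from $K$ to the Puiseux field is an equivalence on finite \'etale schemes. Therefore $T$ has a lift over $K$, and (1) applies.
\end{proof}

\begin{lemma}\label{lem:orbit}
Let $L\supset K$ be a field and let $x,x'\in X(L)$. The following hold in $\CH_0(X^c_L)$.
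\begin{enumerate}
\item[(1)] If $x$ and $x'$ lie in the same $\SL_n(L)$-orbit, then $[x]=[x']$.
\item[(2)] In all cases $|F|\,[x]=|F|\,[x']$.
\end{enumerate}
\end{lemma}

\begin{proof}
A morphism from a dense open subset of $\mathbb P^1_L$ to $X_L$ extends to a morphism $\mathbb P^1_L\to X^c_L$, so its values at $L$-points are rationally equivalent. The group $\SL_n(L)$ is generated by elementary matrices, each of which lies on an affine line through the identity. This proves (1).

The scheme of those $g\in\SL_n$ with $gx=x'$ is finite \'etale of degree $|F|$ over $L$. Apply (1) over each of its residue fields, push forward to $L$, and add. This proves (2).
\end{proof}

By Lemmas \ref{lem:points} and \ref{lem:orbit}, a lift $P$ over a field $L$ has a well-defined class $[P]\in\CH_0(X^c_L)$, namely the class of any point $x$ with $P_x\cong P$.

\section{The obstruction $\delta$ as a condition on planes}\label{sec:delta}

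We now take $N$ to be $2$-nilpotent. Fix a quadratic extension $K'/K$, with non-trivial automorphism $\tau$, and fix the following data:
\begin{itemize}
\item finite-dimensional $\F_\ell$-vector spaces $W$ and $Z$, each with an action of $\tau$;
\item a $\tau$-equivariant alternating bilinear map $[-,-]:W\times W\to Z$;
\item a $\tau$-invariant linear surjection $\rho:W\to V=\F_\ell^d$.
\end{itemize}
A subspace of $W$ is \emph{isotropic} if the bracket vanishes on it.

Let $G_K$ act on $W$ and $Z$ through $\mathrm{Gal}(K'/K)$, and put $W(1)=W\otimes\mu_\ell$ and $Z(2)=Z\otimes\mu_\ell^{\otimes2}$. Let $N$ be the Galois set $W(1)\times Z(2)$ with the group law
\[
(w,c)(w',c')=\big(w+w',\;c+c'+\tfrac12[w,w']\big).
\]
It has exponent $\ell$ and is a central extension
\begin{equation}\label{eq:ext}
1\to Z(2)\to N\to W(1)\to1.
\end{equation}
The map $\rho$ induces a surjection $N\to V(1)=\mu_\ell^d$. For $f\in(K^*)^d$, let $X$ be the variety \eqref{eq:X}. We write $e_1,\dots,e_d$ for the standard basis of $V$, and regard $f$ as the element $\sum_if_i\otimes e_i$ of $K'^*\otimes V$.

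\subsection{The boundary map as a sum of symbols}

Let $\delta:\rH^1(K',W(1))\to\rH^2(K',Z(2))$ be the boundary map of \eqref{eq:ext} over $K'$. Kummer theory identifies its source with $K'^*\otimes W$. Write $\{h\}\in\rH^1(K',\mu_\ell)$ for the Kummer class of $h\in K'^*$.

The relation between such boundary maps and cup products is due to Zarkhin \cite{Zar}. See Wickelgren \cite{Wic} for the case of the free $2$-nilpotent group on two generators, following Ellenberg, and for the evaluation of the resulting class by tame symbols. We need the following form.

\begin{lemma}\label{lem:cup}
If $a=\sum_ih_i\otimes w_i\in K'^*\otimes W$, then
\[
\delta(a)=\tfrac12\sum_{i,j}\big(\{h_i\}\cup\{h_j\}\big)\otimes[w_i,w_j].
\]
\end{lemma}

\begin{proof}
Represent $a$ by the cocycle $\sum_i\{h_i\}\otimes w_i$, and use the equivariant set-theoretic section $w\mapsto(w,0)$ of \eqref{eq:ext}. The boundary is represented by the $2$-cocycle whose value at $(g,g')$ is
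\[
\big(a(g),0\big)\big(g\,a(g'),0\big)\big(a(gg'),0\big)^{-1}=\big(0,\tfrac12[a(g),g\,a(g')]\big).
\]
Expanding the bracket gives the formula.
\end{proof}

For $x\in X(K)$, let $a(x)\in K'^*\otimes W$ be the image of the class of $P_x$ under
\[
\rH^1(K,N)\to\rH^1(K,W(1))\to\rH^1(K',W(1)).
\]
Let $\tau$ act diagonally on $K'^*\otimes W$. Since $a(x)$ comes from a lift of $T$ defined over $K$,
\begin{equation}\label{eq:three}
\rho\,a(x)=f,\qquad\tau\,a(x)=a(x),\qquad\delta\,a(x)=0.
\end{equation}

\subsection{Isotropic planes along an interval of valuations}

\begin{definition}
Let $J\subset\R$ be an open interval. An \emph{interval of valuations} is a family $(\nu_r)_{r\in J}$ of $\tau$-invariant valuations $\nu_r:K'^*\to\R$ with the following property. For each $h\in K'^*$, the function $r\mapsto\nu_r(h)$ is continuous, and $J$ is a finite union of subintervals on each of which this function has the form $\alpha+\beta r$ with $\alpha,\beta\in\Z$.
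\end{definition}

Fix an interval of valuations. For irrational $r\in J$, the equation
\[
\nu_r(h)=\alpha_r(h)+\beta_r(h)\,r
\]
defines $\tau$-invariant homomorphisms $\alpha_r,\beta_r:K'^*\to\Z$. For any $\F_\ell$-vector space $U$, they induce linear maps $K'^*\otimes U\to U$. For $a\in K'^*\otimes U$, put
\[
\Pi_r(a)=\F_\ell\,\alpha_r(a)+\F_\ell\,\beta_r(a)\subset U.
\]

\begin{proposition}\label{prop:chain}
Suppose that $\Pi_r(f)\subset V$ has dimension $2$ for every irrational $r\in J$. Let $x\in X(K)$, and write $\Pi_r=\Pi_r(a(x))$.
\begin{enumerate}
\item[(1)] Each $\Pi_r$ is an isotropic plane contained in $W^\tau$, and $\rho(\Pi_r)=\Pi_r(f)$.
\item[(2)] Any two of the planes $\Pi_r$ are joined by a finite sequence of these planes in which consecutive terms have non-zero intersection.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $a=a(x)=\sum_ih_i\otimes w_i$.

(1) The first equation of \eqref{eq:three} gives $\rho(\Pi_r)=\Pi_r(f)$. In particular $\alpha_r(a)$ and $\beta_r(a)$ are linearly independent. The second equation gives $\Pi_r\subset W^\tau$, because $\alpha_r$ and $\beta_r$ are $\tau$-invariant.

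To use the third equation, consider the bimultiplicative function
\[
(h,h')\mapsto\alpha_r(h)\beta_r(h')-\beta_r(h)\alpha_r(h').
\]
If $h+h'=1$, then $\nu_r(h)=0$, or $\nu_r(h')=0$, or $\nu_r(h)=\nu_r(h')$, and in each case the function vanishes. It therefore defines a homomorphism $\rK_2(K')/\ell\to\F_\ell$. The Merkurjev--Suslin theorem \cite{MS} states that the cup product of Kummer classes induces an isomorphism $\rK_2(K')/\ell\to\rH^2(K',\mu_\ell^{\otimes2})$. Tensoring with $Z$, we obtain a linear map $\rH^2(K',Z(2))\to Z$. By Lemma~\ref{lem:cup}, it sends $\delta(a)=0$ to
\[
\tfrac12\sum_{i,j}\big(\alpha_r(h_i)\beta_r(h_j)-\beta_r(h_i)\alpha_r(h_j)\big)[w_i,w_j]=[\alpha_r(a),\beta_r(a)].
\]
So $\Pi_r$ is isotropic.

(2) The functions $r\mapsto\nu_r(h_i)$ have finitely many break points in all. These are rational, being intersections of distinct lines with integer coefficients. On each component of the complement of the break points, $\Pi_r$ is constant.

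Let $b/c$ be a break point, written in lowest terms, and let $r$ be an irrational number close to it on either side. By continuity,
\[
c\,\alpha_r(h_i)+b\,\beta_r(h_i)=c\,\nu_{b/c}(h_i)\qquad\text{for all }i.
\]
Hence the vector $c\,\alpha_r(a)+b\,\beta_r(a)$ is the same on both sides. It is non-zero, because $\alpha_r(a)$ and $\beta_r(a)$ are independent and $\ell$ does not divide both $b$ and $c$.
\end{proof}

\subsection{Lifts from isotropic sections}\label{ssec:sections}

Isotropic subspaces also produce points of $X$, and rational curves between them. For $I\subset\{1,\dots,d\}$, let $V_I\subset V$ be the span of the $e_i$ with $i\in I$, and let $T_I$ be the $\mu_\ell^I$-torsor given by $y_i^\ell=f_i$ for $i\in I$. Let $L\supset K$ be a field in which an $\ell$-th root of $f_i$ has been chosen for each $i\notin I$. These roots give a $\mu_\ell^I$-equivariant embedding $T_I\subset T$ over $L$.

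An \emph{isotropic section} is a linear map $s:V_I\to W$ with isotropic image such that $\rho s$ is the inclusion of $V_I$ in $V$. Suppose that $s(V_I)\subset W^\tau$, or that $L$ is given as an extension of $K'$. Then $\zeta\mapsto(s(\zeta),0)$ is a homomorphism $\mu_\ell^I=V_I(1)\to N$ defined over $L$. The induced torsor
\[
P(s)=T_I\times^{\mu_\ell^I}N,\qquad\text{with the map }(y,g)\mapsto y\,\rho(g)\text{ to }T,
\]
is a lift of $T$ over $L$. If $s$ is the restriction of an isotropic section $\tilde s:V\to W$ and $L\supset K'$, then the embedding $T_I\subset T$ induces an isomorphism of lifts $P(s)\cong P(\tilde s)$.

\begin{lemma}\label{lem:move}
Suppose that $L\supset K'$. Let $s,s':V_I\to W$ be isotropic sections such that $s(V_I)+s'(V_I)$ is isotropic. Then $[P(s)]=[P(s')]$ in $\CH_0(X^c_L)$.
\end{lemma}

\begin{proof}
Let $S\subset\operatorname{Spec}L[u]$ be the open subset on which the functions $1-u+uf_i$, for $i\in I$, are invertible. It contains $u=0$ and $u=1$. Let $T'\to S$ be the $\mu_\ell^I$-torsor of $\ell$-th roots of these functions. By hypothesis,
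\[
\mu_\ell^I\times\mu_\ell^I\to N,\qquad(\zeta,\zeta')\mapsto\big(s(\zeta)+(s'-s)(\zeta'),\,0\big)
\]
is a homomorphism, and its composite with $\rho$ is the first projection. The $N$-torsor induced from $T_I\times T'$ is therefore a lift of $T$ over $S$.

The map $y\mapsto(y,1)$ identifies the fiber of this lift at $u=0$ with $P(s)$. At $u=1$ we have $T'=T_I$, and the map $y\mapsto(y,y)$ identifies the fiber with $P(s')$. By Lemma~\ref{lem:points}, the lift comes from a morphism $S\to X$, whose values at $0$ and $1$ are rationally equivalent on $X^c_L$.
\end{proof}

\section{Evaluating $\delta$ for a hexagon of abelian groups}\label{sec:hex}

We keep the notation of Section~\ref{sec:delta} and now choose $W$ and $Z$. Proposition~\ref{prop:chain} involves only $W^\tau$, whereas Lemma~\ref{lem:move} can use all of $W$. We use this difference to attach to rational points an invariant (Corollary~\ref{cor:type}) which zero-cycles do not detect (Proposition~\ref{prop:cycle}).

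\subsection{Definition of the group}\label{ssec:hexdef}

Fix subsets $I_1,I_2\subset\{1,\dots,d\}$, and write $V_j=V_{I_j}$. For $j=1,2$, let $A_j$ be a copy of $V_j$, and let $B_j$ and $B_j'$ be copies of $V$. Place these six spaces at the vertices of a hexagon:
\[
\xymatrix@R=1.2em{
&B_1\ar@{-}[r]&B_2\ar@{-}[dr]&\\
A_1\ar@{-}[ur]\ar@{-}[dr]&&&A_2\\
&B_1'\ar@{-}[r]&B_2'\ar@{-}[ur]&
}
\]
Let $W$ be their direct sum. For a vertex $U$ and $w\in W$, write $w_U\in V$ for the component of $w$ in $U$. Define $\rho(w)=\sum_Uw_U$. Let $\tau$ act as the identity on $A_1$ and $A_2$, and let it interchange $B_j$ and $B_j'$ through their identifications with $V$.

Let $Z$ be the quotient of $\Lambda^2W$ by the sum of the subspaces $\Lambda^2(U\oplus U')$ for the six edges $\{U,U'\}$. Let $[w,w']$ be the image of $w\wedge w'$ in $Z$. Since $\tau$ permutes the edges, it acts on $Z$ and the bracket is equivariant. The resulting group $N$ is a $2$-nilpotent quotient of the graph product of the six abelian groups.

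The space $Z$ is the direct sum of the $U\otimes U'$ over the unordered pairs of distinct non-adjacent vertices. Thus $[w,w']=0$ if and only if
\begin{equation}\label{eq:commute}
w_U\otimes w'_{U'}=w'_U\otimes w_{U'}\qquad\text{for all distinct non-adjacent }U,U'.
\end{equation}

Suppose that $d\ge2$. Then the kernel $F$ of $N\to\mu_\ell^d$ is not abelian. Indeed, for $i=1,2$, take the vector with component $e_i$ in $B_1$, component $-e_i$ in $B_1'$, and all other components $0$. These two vectors lie in $\ker\rho$, and they violate \eqref{eq:commute} for the pair $(B_1,B_1')$. So $F$ has exponent $\ell$ and class exactly $2$.

\subsection{The type of a rational point}

Put $W_j=(A_j\oplus B_j\oplus B_j')^\tau$, so that $W^\tau=W_1\oplus W_2$.

\begin{lemma}\label{lem:planes}
Every isotropic plane $\Pi\subset W^\tau$ is contained in $W_1$ or in $W_2$. If $\Pi\subset W_j$, then the image of $\rho(\Pi)$ in $V/V_j$ has dimension at most $1$.
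\end{lemma}

\begin{proof}
For $w\in W^\tau$ we have $w_{B_j}=w_{B_j'}$. So the projection of $W^\tau$ to $W_j$ can be identified with the map $p_j(w)=(w_{A_j},w_{B_j})$.

Let $w,w'$ be a basis of $\Pi$. The pairs $(A_1,A_2)$, $(A_1,B_2)$, $(B_1,A_2)$ and $(B_1,B_2')$ are non-adjacent, and the four corresponding equations \eqref{eq:commute} together say that
\[
p_1(w)\otimes p_2(w')=p_1(w')\otimes p_2(w).
\]
Equivalently, for all linear forms $\lambda_1$ on $W_1$ and $\lambda_2$ on $W_2$, the restrictions of $\lambda_1p_1$ and $\lambda_2p_2$ to $\Pi$ are linearly dependent. If neither $p_1$ nor $p_2$ vanished on $\Pi$, all these restrictions would be multiples of a single form. This is impossible, since $(p_1,p_2)$ is injective and $\dim\Pi=2$. The first claim follows.

Now let $\Pi\subset W_j$. Equation \eqref{eq:commute} for the non-adjacent pair $(B_j,B_j')$ shows that $w_{B_j}$ and $w'_{B_j}$ are linearly dependent. Modulo $V_j$ we have $\rho(w)\equiv2w_{B_j}$ and $\rho(w')\equiv2w'_{B_j}$, which gives the second claim.
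\end{proof}

\begin{corollary}\label{cor:type}
Under the hypothesis of Proposition~\ref{prop:chain}, each $x\in X(K)$ has a \emph{type} $j\in\{1,2\}$ such that $\Pi_r(a(x))\subset W_j$ for every irrational $r\in J$. If there is a point of type $j$, then the image of $\Pi_r(f)$ in $V/V_j$ has dimension at most $1$ for every irrational $r\in J$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:chain}(1) and Lemma~\ref{lem:planes}, each plane $\Pi_r(a(x))$ lies in $W_1$ or in $W_2$. Since $W_1\cap W_2=0$, Proposition~\ref{prop:chain}(2) shows that they all lie in the same one. The last assertion is the second claim of Lemma~\ref{lem:planes}.
\end{proof}

\subsection{A zero-cycle of degree $1$}

For each vertex $U$, let $s_U$ be the identification of $V$, or of $V_j$ when $U=A_j$, with $U\subset W$. It is an isotropic section in the sense of \ref{ssec:sections}, and $s_{A_j}$ takes values in $W^\tau$.

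\begin{proposition}\label{prop:cycle}
There is a zero-cycle $z$ of degree $1$ on $X$ with the following property. Let $j\in\{1,2\}$, and let $L\supset K$ be a field in which $f_i$ is an $\ell$-th power for every $i\notin I_j$. Then there is a point $x\in X(L)$ with $P_x\cong P(s_{A_j})$, and $[x]=z$ in $\CH_0(X^c_L)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:points}, there is a point $y\in X(K')$ with lift $P(s_{B_1})$. Let $z'$ be its push-forward to $X$, a zero-cycle of degree $2$.

Over each residue field of $T$, the torsor $T$ is trivial and so has a lift. Hence there is a $K$-morphism $T\to X$. Let $z''$ be the push-forward of the fundamental cycle of $T$, a zero-cycle of degree $\ell^d$. Write the odd number $|F|\,\ell^d$ as $2m+1$, and put
\[
z=|F|\,z''-m\,z'.
\]
This cycle has degree $1$.

Now let $j$ and $L$ be as in the statement, and choose the required $\ell$-th roots. The lift $P(s_{A_j})$ is defined over $L$, so $x$ exists by Lemma~\ref{lem:points}. Let $L'$ be a field factor of $L\otimes_KK'$. The subspaces $A_j\oplus B_j$ and $B_1\oplus B_2$ are isotropic. Apply Lemma~\ref{lem:move}, first with $I=I_j$ and then with $I=\{1,\dots,d\}$. In $\CH_0(X^c_{L'})$ this gives
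\[
[x]=[P(s_{A_j})]=[P(s_{B_j}|_{V_j})]=[P(s_{B_j})]=[P(s_{B_1})]=[y].
\]
Pushing forward to $L$ and summing over the factors $L'$, we find that $2[x]=z'$ in $\CH_0(X^c_L)$.

In the same way, apply Lemma~\ref{lem:orbit}(2) over each residue field of $T_L$, to $x$ and the point given by $T\to X$. Pushing forward and summing gives $|F|\,\ell^d[x]=|F|\,z''$. Therefore $z=(2m+1)[x]-2m[x]=[x]$ in $\CH_0(X^c_L)$.
\end{proof}

\section{Evaluating $\delta$ over function fields of curves}\label{sec:main}

Let $k$ be a complete discretely valued field of characteristic $0$, with ring of integers $\mathcal O$ and uniformizer $\pi$. The residue field need not be finite. Let $C$ be a smooth, projective, geometrically integral curve over $k$, and let $K=k(C)$. Fix an odd prime $\ell$ which is invertible in $\mathcal O$ and does not divide the degree of some closed point of $C$. All but finitely many primes qualify.

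\subsection{An interval of Gauss valuations}

\begin{lemma}\label{lem:interval}
There are a quadratic extension $K'/K$, an element $t\in K^*$, an integer $e>0$ prime to $\ell$, and an interval of valuations indexed by $J=(-2e,\infty)$, such that
\[
\nu_r(\pi)=e\quad\text{and}\quad\nu_r(t)=r\qquad\text{for all }r\in J.
\]
\end{lemma}

\begin{proof}
Let $Q$ be a closed point of $C$ whose residue field $k_1$ has degree prime to $\ell$ over $k$. Let $t_0\in K$ be a uniformizer at $Q$, so that the completion of $K$ at $Q$ is $k_1((t_0))$. Choose $\epsilon\in K$, regular at $Q$, whose value $\epsilon_0$ at $Q$ is a uniformizer of $k_1$. Put $K'=K(\sqrt\epsilon)$ and $k_2=k_1(\sqrt{\epsilon_0})$.

The series $\epsilon/\epsilon_0\in1+t_0k_1[[t_0]]$ is a square. So $K'$ is a quadratic extension of $K$ contained in $k_2((t_0))$, and $\tau$ is induced by the action of $\mathrm{Gal}(k_2/k_1)$ on coefficients. Let $\ord$ be the valuation of $k_2$ with value group $\Z$, and let $e=\ord\pi$. Then $e$ divides $2[k_1:k]$, so it is prime to $\ell$.

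Write $K'=k(t_0,\theta)$ with $\theta\in k_2[[t_0]]$. Being algebraic over $k(t_0)$, the series $\theta$ has positive radius of convergence. Put $t=t_0/\pi^m$ with $m$ large. Then $\theta$ belongs to the ring
\[
R=\Big\{\sum_{i\ge0}c_it^i\in k_2[[t]]\ :\ \ord c_i-2ei\to\infty\Big\},
\]
so $K'$ is contained in the fraction field of $R$. For $r\ge-2e$, the formula
\begin{equation}\label{eq:gauss}
\nu_r\Big(\sum_ic_it^i\Big)=\min_i\,(\ord c_i+ir)
\end{equation}
defines a valuation on $R$ by Gauss's lemma, and hence a valuation on $K'$. It is $\tau$-invariant because $\ord$ is Galois invariant.

Given a non-zero element of $R$, let $i_0$ be an index attaining the minimum at $r=-2e$. For $r>-2e$ the minimum is attained at an index $i\le i_0$. So \eqref{eq:gauss} is the minimum of finitely many functions $\alpha+\beta r$ with $\alpha,\beta\in\Z$. The required property of $\nu_r(h)$ follows for every quotient $h$ of non-zero elements of $R$.
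\end{proof}

\begin{example}\label{ex:rational}
If $K=k(t)$, one can take $K'=k'(t)$ with $k'=k(\sqrt\pi)$, and $e=2$. Formula \eqref{eq:gauss}, applied to polynomials, then defines an interval of valuations with $J=\R$.
\end{example}

\subsection{Completions at discrete valuations}

\begin{lemma}\label{lem:hensel}
For every discrete valuation $v$ of $K$, the completion $K_v$ has a henselian valuation $\omega$ with $\omega(\pi)>0$ and $\omega(\ell)=0$.
\end{lemma}

\begin{proof}
The group $1+\pi\mathcal O$ is $\ell$-divisible, so $v$ vanishes on it. Hence $v\ge0$ on $\pi\mathcal O$. For $u\in\mathcal O^*$, the elements $u^m\pi$ with $m\in\Z$ all lie in $\pi\mathcal O$, which forces $v(u)=0$. In particular $v(\ell)=0$.

If $v(\pi)>0$, take $\omega=v$. Otherwise $v$ is trivial on $k$ and comes from a closed point of $C$. Its residue field is then a finite extension of $k$, and we let $\omega$ be the composite of $v$ with the valuation of this residue field. A composite of two henselian valuations is henselian.
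\end{proof}

\subsection{Reciprocity laws do not control the Hasse principle}

Take $K'$, $t$ and $(\nu_r)$ from Lemma~\ref{lem:interval}. Let $X$ be the variety of Section~\ref{sec:hex} for $d=6$ and
\begin{equation}\label{eq:data}
\begin{gathered}
f=\big(\pi,\ t,\ 1+\pi/t,\ 1+\pi^2/t,\ 1+t,\ 1+\pi t\big),\\
I_1=\{1,2,3,4\},\qquad I_2=\{1,2,5,6\}.
\end{gathered}
\end{equation}
Let $z$ be the zero-cycle of degree $1$ given by Proposition~\ref{prop:cycle}.

\begin{theorem}\label{thm:HP}
The variety $X$ is a homogeneous space of $\SL_n$ over $K$ whose geometric stabilizer is a finite group of exponent $\ell$ and nilpotency class $2$. For any smooth projective compactification $X^c$, the following hold.
\begin{enumerate}
\item[(i)] $X^c(K)=\emptyset$.
\item[(ii)] For every discrete valuation $v$ of $K$, there is a point $x_v\in X(K_v)$ with $[x_v]=z$ in $\CH_0(X^c_{K_v})$.
\item[(iii)] The family $(x_v)$ is cohomologically global.
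\end{enumerate}
\end{theorem}

\begin{remark}
(1) Nilpotency class $2$ is the least possible. If the stabilizer of a homogeneous space of $\SL_n$ is commutative, the existence of a rational point is equivalent to the vanishing of a class in an abelian $\rH^2$. By restriction and corestriction, a zero-cycle of degree $1$ then forces a rational point.

(2) The stabilizer is supersolvable in the sense of \cite{HW}. Indeed, complete $\tau$-stable flags in $Z$ and in $\ker(\rho:W\to V)$ give a filtration of $F$, with cyclic quotients, by subgroups which are Galois stable and normal in $N$.

(3) Nothing is gained by applying reciprocity laws to \'etale covers of $X^c$. Being geometrically unirational, $X^c$ is geometrically simply connected \cite{Serre}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:HP}]
The geometric stabilizer is $F$, which was described in \ref{ssec:hexdef}.

(i) By Lemma~\ref{lem:points}(2), it suffices to show that $X(K)=\emptyset$. For every irrational $r\in J$, the first two coordinates of $\alpha_r(f)$ are $(e,0)$, and those of $\beta_r(f)$ are $(0,1)$. Since $\ell\nmid e$, the space $\Pi_r(f)$ is a plane, and Corollary~\ref{cor:type} applies. Near the two ends of $J$, the values $\nu_r(f_i)$ are as follows.
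\[
\begin{array}{c|cccccc}
&f_1&f_2&f_3&f_4&f_5&f_6\\\hline
-2e<r<-e&e&r&0&0&r&e+r\\
r>2e&e&r&e-r&2e-r&0&0
\end{array}
\]
The quotient $V/V_1$ has basis $e_5,e_6$. For $-2e<r<-e$, the images of $\alpha_r(f)$ and $\beta_r(f)$ in it are $(0,e)$ and $(1,1)$. These are independent, so there is no point of type $1$.

The quotient $V/V_2$ has basis $e_3,e_4$. For $r>2e$, the images of $\alpha_r(f)$ and $\beta_r(f)$ in it are $(e,2e)$ and $(-1,-1)$. These are independent, so there is no point of type $2$. Hence $X(K)=\emptyset$.

(ii) Let $\omega$ be the valuation on $K_v$ given by Lemma~\ref{lem:hensel}. By Hensel's lemma, $1+h$ is an $\ell$-th power in $K_v$ whenever $\omega(h)>0$. If $\omega(t)>0$, then $f_5$ and $f_6$ are $\ell$-th powers, and Proposition~\ref{prop:cycle} applies with $j=1$. If $\omega(t)\le0$, then $\omega(\pi/t)>0$ and $\omega(\pi^2/t)>0$. In that case $f_3$ and $f_4$ are $\ell$-th powers, and Proposition~\ref{prop:cycle} applies with $j=2$.

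(iii) This follows from (ii) and Lemma~\ref{lem:global}.
\end{proof}

\begin{example}
For $K=\Q_p(t)$ with $p\ne3$, one can take $\ell=3$, $\pi=p$ and $K'=K(\sqrt p)$ in \eqref{eq:data}. Then $\dim W=32$ and $\dim Z=256$, so the stabilizer has order $3^{282}$. We have not tried to minimize this order.
\end{example}

\subsection{Reciprocity laws do not control weak approximation}

Now let $K=k(t)$, with completions $K_0=k((t))$ and $K_\infty=k((1/t))$. Take $K'$ and $(\nu_r)_{r\in\R}$ from Example~\ref{ex:rational}. Let $X$ be the variety of Section~\ref{sec:hex} for
\[
d=2,\qquad f=(\pi,t),\qquad I_1=I_2=\{1,2\}.
\]

\begin{theorem}\label{thm:WA}
We have $X\cong\SL_n/G$ for a finite \'etale $K$-group $G$ of exponent $\ell$ and nilpotency class $2$. There are points $x_1,x_2\in X(K)$, rationally equivalent on $X^c$, such that $(x_1,x_2)$ is not in the closure of $X(K)$ in $X(K_0)\times X(K_\infty)$.

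In particular, the family equal to $x_2$ at $\infty$ and to $x_1$ at every other discrete valuation is cohomologically global, but it is not a limit of rational points.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:cycle} with $L=K$. It gives points $x_j\in X(K)$ with lifts $P(s_{A_j})$, and $[x_1]=z=[x_2]$. Let $G$ be the stabilizer of $x_1$. We have
\[
a(x_j)=\pi\otimes s_{A_j}(e_1)+t\otimes s_{A_j}(e_2),
\]
so $\Pi_r(a(x_j))=A_j\subset W_j$ for all irrational $r$.

Orbit maps for $\SL_n$ on $X$ are \'etale, so the orbits $\SL_n(K_0)\,x_1$ and $\SL_n(K_\infty)\,x_2$ are open in $X(K_0)$ and $X(K_\infty)$ respectively. Suppose that $x\in X(K)$ lies in both. By Lemma~\ref{lem:points}, the elements $a(x)$ and $a(x_1)$ have the same image in $k'((t))^*\otimes W$.

If $h\in k'(t)^*$ has leading term $ct^i$ at $t=0$, then $(\alpha_r(h),\beta_r(h))=(\ord c,\,i)$ for all sufficiently large irrational $r$. The right side is the value at $h$ of a homomorphism $k'((t))^*\to\Z^2$. It follows that $\Pi_r(a(x))=A_1$ for $r\gg0$. The same argument with leading terms at $t=\infty$ gives $\Pi_r(a(x))=A_2$ for $r\ll0$. Since $\Pi_r(f)=V$ for all irrational $r$, Corollary~\ref{cor:type} applies, and these two equalities contradict it.

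The last assertion follows from Lemma~\ref{lem:global}.
\end{proof}

\end{document}
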